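\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Jacobians of Sobolev homeomorphisms and their weak limits at the critical exponent}
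\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We show that in $\R^4$ neither a $W^{1,2}$ homeomorphism nor a weak limit of such homeomorphisms can have a Jacobian that changes sign. For every $n\geq5$ we construct a $W^{1,\lfloor n/2\rfloor}$ homeomorphism of a cube which is the identity on the boundary and has negative Jacobian almost everywhere. This settles the last case of Haj\l{}asz's problem. We also extend the theorem on weak-* limits of $BV$ homeomorphisms to all dimensions, with the Lorentz space $L^{\lfloor n/2\rfloor,1}$ in place of measures.

\section{Introduction}

The aim of this paper is to decide, in every dimension, which Sobolev exponents force weak limits of sense-preserving homeomorphisms to have a non-negative Jacobian. Such limits arise from minimizing sequences in Nonlinear Elasticity and Geometric Function Theory, where one needs to know that the limit does not reverse the orientation. For a single homeomorphism the question was posed by Haj\l{}asz in 2001 (see \cite{GH}). Throughout the paper we write
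$$m=\left\lfloor \frac n2\right\rfloor .$$

The authors of \cite{HM} proved that a sense-preserving homeomorphism $f\in W^{1,p}$ satisfies $J_f\geq0$ almost everywhere if $n\leq 3$ and $p\geq1$, or if $n\geq4$ and $p>m$. In the latter case it is enough that $Df$ belongs to the Lorentz space $L^{m,1}$. Weak limits in $W^{1,p}$ were treated in \cite{HO} for the same values of $p$. Recently, the author of \cite{Petr} proved the endpoint statement for $n\leq3$, which covers weak-* limits of $BV$ homeomorphisms. In the opposite direction, homeomorphisms whose Jacobian changes sign exist for $n\geq4$ and $p<m$ (\cite{HV}, \cite{CHT}), and for $n=4$ and $p<\frac32$ a sense-preserving homeomorphism can even have $J_f<0$ almost everywhere (\cite{CDH}). The critical case $p=m$, $n\geq4$, remained open even for a single homeomorphism (\cite[Open problem 9]{Hencl}, \cite{Petr}). The closest result is in \cite{GH}, where $J_f\geq 0$ is proved under additional assumptions, which include Sobolev regularity of $f^{-1}$.

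Our first result extends the theorem of \cite{Petr} on the sign of the Jacobian to all dimensions. For $n=4$ it reaches the critical Sobolev space.

\begin{theorem}\label{thm:limit}
Let $n\geq2$ and let $\Omega\subset\R^n$ be a domain. Let $f_k:\Omega\to\R^n$ be sense-preserving homeomorphisms converging to $f$ in $L^1_{\rm loc}$. Assume that the weak derivatives $Df_k$ are bounded
\begin{itemize}
\item[(a)] in the space of finite measures, if $n\in\{2,3\}$,
\item[(b)] in $L^2$, if $n=4$,
\item[(c)] in $L^{m,1}$, if $n\geq5$.
\end{itemize}
Then $J_f\geq0$ almost everywhere in $\Omega$.
\end{theorem}

Part (a) is the result of \cite{Petr}, and our proof covers it at no extra cost. Part (b) is new already for a constant sequence, that is, for one $W^{1,2}$ homeomorphism in $\R^4$. The case of a constant sequence also shows that $f_k$ is sense-preserving as soon as $J_{f_k}>0$ on a set of positive measure, which is the hypothesis used in \cite{Petr}.

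Our second result shows that the analogue of (b) fails in every higher dimension. Let $R(x)=(x_1,\dots,x_{n-1},-x_n)$.

\begin{theorem}\label{thm:example}
Let $n\geq5$ and $p=m$, or let $n=4$ and $1\leq p<2$. Put $Q=[-1,1]^n$. Then there is a homeomorphism $f\in W^{1,p}(Q,\R^n)$ of $Q$ onto itself such that $f=\id$ on $\partial Q$ and $J_f<0$ almost everywhere.

Moreover, for every $a\in(0,1)$ there are bi-Lipschitz homeomorphisms $f_k$ of $Q$, with $f_k=\id$ on $\partial Q$ and $J_{f_k}>0$ almost everywhere, which converge weakly in $W^{1,p}$ to a mapping equal to $R$ on $[-a,a]^n$.
\end{theorem}

Since $L^p\subset L^{m,1}$ locally for $p>m$, the two theorems together cover all pairs $(n,p)$.

\begin{cor}
Let $n\geq2$ and $1\leq p<\infty$. If $p>m$, or if $p=m$ and $n\leq4$, then every weak $W^{1,p}$ limit of sense-preserving homeomorphisms has $J_f\geq0$ almost everywhere. In all other cases there is a sense-preserving $W^{1,p}$ homeomorphism with $J_f<0$ almost everywhere.
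\end{cor}

Theorem \ref{thm:example} also answers Open problems 10 and 3 of \cite{Hencl}. The former asks for $J_f<0$ almost everywhere for every $p<m$. The latter asks for a counterexample to the Ball--Evans approximation problem with $p\geq m$. To obtain one for $n\geq5$, extend $f$ by the identity to a larger cube. The Jacobian then takes both signs, so the extension is not a strong $W^{1,m}$ limit of diffeomorphisms or of piecewise affine homeomorphisms. We do not address optimality in scales finer than that of the spaces $W^{1,p}$.

Section \ref{sec:intuition} describes the ideas, and Section \ref{sec:prelim} collects standard facts. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit} and Theorem \ref{thm:example} in Section \ref{sec:example}. These two sections are independent of each other, and each begins with the new tools it needs.

\subsection{Geometric intuition}\label{sec:intuition}

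\subsubsection{Intuition behind the proof of Theorem \ref{thm:limit}}

If $J_f<0$ on a set of positive measure, a blow-up produces a mapping $g$ which is close to the identity in measure but reverses linking numbers. As in \cite{Petr}, we use that bounded energy cannot pay for oscillation at every scale. We separate the scales by the size of $|f_k-f|$, so that different scales use disjoint sets. At a suitable scale, $g$ has almost no energy where it is moderately far from the identity. In cases (a) and (c) this makes $g$ uniformly close to the identity on a pair of linked spheres, which is impossible by the argument of \cite{HM}.

In case (b) we have uniform control only on curves. The image of a surface may have long tentacles, but their area is small, so a typical surface \emph{in the target} misses them. We therefore use three surfaces in $\R^4$: a sphere and a torus, to which we apply $g$, and a second torus, which stays in place. The linking numbers of such a triple satisfy a quadratic identity. The mapping $g$ changes the sign of one side of this identity and preserves the other.

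\subsubsection{Intuition behind the proof of Theorem \ref{thm:example}}

As in \cite{HV} and \cite{CHT}, we shrink a Cantor set of positive measure to a thin one, imitate the reflection $R$ by a sense-preserving mapping, and expand again. We divide the complement of the Cantor set into cubes. By squeezing the cubes towards their faces, a device familiar from \cite{White}, we only have to control the energy on the $m$-dimensional skeleton.

On the skeleton we imitate $R$ by moving points vertically. The obstacle is that two points on one vertical line must keep their order. For odd $n$, a skeleton in general position has only isolated pairs of this kind. Points have zero $m$-capacity in dimension $m\geq2$, so thin tentacles restore the order at almost no cost. This is an analytic form of van Kampen's finger move; see \cite{BHM} for another use of such tentacles.

For even $n$ the pairs form segments, which have positive capacity. We cut a segment into $N$ pieces. Over the odd pieces we pull the lower sheet down, and over the even pieces we pull the upper sheet up. After a reparametrization, each of these $N$ tentacles costs $N^{1-m}$. The total $N^{2-m}$ is small when $m\geq3$, which leaves out exactly $n=4$. This zigzag plays the role of the Whitney trick. It was suggested by the observation in \cite{BCFK} that homotopies of paths are generated by inserting and deleting backtracking.

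\section{Preliminaries}\label{sec:prelim}

We denote the open unit ball in $\R^n$ by $\B$. The symbol $|A|$ means the Lebesgue measure of a set or the operator norm of a matrix. On a sphere, cube or simplex of lower dimension, derivatives are tangential and integrals are taken with respect to the Hausdorff measure of that dimension. The letter $c$ stands for constants whose value may vary. A homeomorphism $f:\Omega\to\R^n$ is understood to be onto its image. It is \emph{sense-preserving} if its local degree is $1$ and \emph{sense-reversing} if it is $-1$.

\subsection{Linking number}

A \emph{link} is a pair of continuous mappings $\alpha:M\to\R^n$, $\beta:N\to\R^n$ with disjoint images, where $M$ and $N$ are closed oriented manifolds with $\dim M+\dim N=n-1$. Its \emph{linking number} $\lk(\alpha,\beta)$ is the degree of
$$M\times N\to\Ss^{n-1},\qquad (s,t)\mapsto\frac{\alpha(s)-\beta(t)}{|\alpha(s)-\beta(t)|}.$$
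It does not change under homotopies through links. If $M$ is the boundary of a disc $\Delta$ and $\bar\alpha$ extends $\alpha$ to $\Delta$, then
\begin{equation}\label{eq:lkdeg}
\lk(\alpha,\beta)=\deg\big((s,t)\mapsto\bar\alpha(s)-\beta(t),\,0,\,\Delta\times N\big).
\end{equation}
We need the following well-known fact for tori as well as spheres, so we recall its proof.

\begin{proposition}\label{prop:lk}
Let $f:\B\to\R^n$ be a homeomorphism and let $(\alpha,\beta)$ be a link in $\B$. Then $\lk(f\circ\alpha,f\circ\beta)$ equals $\lk(\alpha,\beta)$ if $f$ is sense-preserving, and $-\lk(\alpha,\beta)$ if $f$ is sense-reversing.
\end{proposition}

\begin{proof}
For distinct $x,y\in\B$, the polygonal path
$$(x,y)\to\Big(\frac x4,\frac y4\Big)\to\Big(\frac{x-y}4,0\Big)\to\Big(\frac{x-y}{2|x-y|},0\Big)$$
consists of pairs of distinct points of $\B$. Hence the mapping that defines $\lk(f\circ\alpha,f\circ\beta)$ is homotopic to the one that defines $\lk(\alpha,\beta)$, followed by $\xi\mapsto\frac{f(\xi/2)-f(0)}{|f(\xi/2)-f(0)|}$. The degree of the last mapping is the local degree of $f$.
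\end{proof}

\subsection{BV and Lorentz spaces}

For $f\in BV_{\rm loc}(\Omega,\R^n)$, let $\nabla f$ be the density of the absolutely continuous part of $Df$, and let $J_f=\det\nabla f$. Locally, outside a set of arbitrarily small measure, we have $f=F$ and $\nabla f=DF$ for some $F\in\mathcal C^1(\R^n,\R^n)$ (\cite[Section 6.6]{EG}). The limit in Theorem \ref{thm:limit} belongs to $BV_{\rm loc}$ in all three cases.

On a measure space $(X,\mu)$ we use the Lorentz norm
$$\|w\|_{L^{m,1}(X)}=\int_0^\infty\mu(\{|w|>t\})^{1/m}\,dt .$$
For $m=1$ it is the $L^1$ norm. If $\Sigma$ is a round $m$-dimensional sphere and $\varphi:\Sigma\to\R$ is Lipschitz, then by the Sobolev embedding of \cite{Stein}
\begin{equation}\label{eq:stein}
\max_\Sigma\varphi-\min_\Sigma\varphi\leq c\,\|D\varphi\|_{L^{m,1}(\Sigma)}.
\end{equation}

For functions on subsets of $\R^n$, we write $\|\cdot\|$ for the $L^2$ norm if $n=4$ and for the $L^{m,1}$ norm otherwise. In both cases $\|\one_A\|^m=|A|$ and $\|w(r\,\cdot)\|^m=r^{-n}\|w\|^m$. Moreover,
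\begin{equation}\label{eq:super}
\sum_i\|w\one_{A_i}\|^m\leq\|w\|^m\quad\text{for pairwise disjoint sets }A_i.
\end{equation}
For the Lorentz norm, \eqref{eq:super} is Minkowski's integral inequality in $\ell^m$.

\subsection{Piecewise analytic mappings}

We use the basic facts on piecewise linear (PL) mappings and locally finite triangulations from \cite{RS}. A continuous mapping $G$ on an open set is called \emph{piecewise analytic} if every point has a neighborhood on which $G(y)\in\{G_1(y),\dots,G_N(y)\}$ for finitely many real-analytic mappings $G_i$. This class contains the PL mappings and is closed under sums, products, compositions, maxima and minima. Its members are locally Lipschitz. They are analytic outside a relatively closed null set, because two distinct analytic mappings on a ball agree only on a null set.

\begin{lemma}\label{lem:chain}
Let $G$ be piecewise analytic. Let $\phi_k,\phi$ be locally Lipschitz mappings from an open subset of $\R^j$ to the domain of $G$. If $\phi_k\to\phi$ and $D\phi_k\to D\phi$ almost everywhere, then $D(G\circ\phi_k)\to D(G\circ\phi)$ almost everywhere.
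\end{lemma}

\begin{proof}
Cover the domain of $G$ by countably many neighborhoods as in the definition. Two Lipschitz mappings have the same derivative almost everywhere on the set where they agree. So, for almost every $x$ and all $i,k$, the equality $G(\phi_k(x))=G_i(\phi_k(x))$ implies $D(G\circ\phi_k)(x)=DG_i(\phi_k(x))D\phi_k(x)$, and the same holds for $\phi$. Fix such an $x$ and a neighborhood containing $\phi(x)$. If an index $i$ occurs for infinitely many $k$, then $G(\phi(x))=G_i(\phi(x))$ by continuity. Along these $k$ the derivatives converge to $DG_i(\phi(x))D\phi(x)=D(G\circ\phi)(x)$. There are only finitely many indices $i$, so the whole sequence converges.
\end{proof}

\section{Weak limits of homeomorphisms}\label{sec:limit}

\subsection{The sign of the Jacobian - new tools}

The first lemma selects a scale at which the energy does not concentrate.

\begin{lemma}[Good Scale Lemma]\label{lem:scale}
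In the setting of Theorem \ref{thm:limit}, suppose that $J_f<0$ on a set of positive measure. Then for all $\delta,\eps\in(0,1)$ there is a smooth mapping $g:\B\to\R^n$ with the following properties.
\begin{itemize}
\item[(i)] If $|x-y|\geq\delta$, then $g(x)\neq g(y)$. If the components of a link $(\alpha,\beta)$ in $\B$ are at distance at least $\delta$, then $\lk(g\circ\alpha,g\circ\beta)=-\lk(\alpha,\beta)$.
\item[(ii)] With $u=g-\id$, the function $w=\one_{\{|u|\geq\delta\}}+|Dg|\one_{\{\delta\leq|u|\leq2\}}$ satisfies $\|w\|<\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $F\in\mathcal C^1(\R^n,\R^n)$ and a compact set $E\subset\Omega$ of positive measure on which $f=F$ and $J_F<0$. Let $\Lambda\geq1$ bound $|DF|$ and $|(DF)^{-1}|$ on $E$. Put $\theta=\delta/(2\Lambda)$ and $\eps_1=(\eps/2)^m$. By the density theorem and Egorov's theorem, there are $E'\subset E$ of positive measure and $r_0>0$ such that the $r_0$-neighborhood $\Omega'$ of $E$ is compactly contained in $\Omega$ and, for $x_0\in E'$, $r\leq r_0$ and $x\in B(x_0,r)$,
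\begin{equation}\label{eq:density}
|B(x_0,r)\setminus E|<\tfrac12\eps_1r^n,\qquad |F(x)-F(x_0)-DF(x_0)(x-x_0)|\leq\theta r.
\end{equation}

Let $N\in\N$ be large. Choose $r_0>r_1>\dots>r_N>0$ so that the intervals $I_j=[\theta r_j,3\Lambda r_j]$, $1\le j\le N$, are pairwise disjoint. Take $k$ large and then a sufficiently fine mollification $G$ of $f_k$. Since $f_k$ is continuous and injective on $\overline{\Omega'}$, we can arrange that
\begin{gather}
|\{x\in\Omega':|G(x)-f(x)|\geq\theta r_N\}|<\tfrac12\eps_1r_N^n,\label{eq:Gf}\\
2\sup_{\Omega'}|G-f_k|<|f_k(x)-f_k(y)|\quad\text{for }x,y\in\Omega',\ |x-y|\geq\delta r_N.\label{eq:Gfk}
\end{gather}
We also have $\|DG\,\one_{\Omega'}\|\leq M$, where $M$ depends only on the assumed bound for the derivatives $Df_k$.

By \eqref{eq:super} there is $j$ such that $A=\{x\in\Omega':|G(x)-F(x)|\in I_j\}$ satisfies $\|DG\,\one_A\|^m\leq M^m/N$. Put $r=r_j$. A maximal $2r$-separated subset of $E'$ has at least $|E'|/|B(0,2r)|$ points, and the balls of radius $r$ around them are disjoint. By \eqref{eq:super} again, one of these points $x_0$ satisfies
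\begin{equation}\label{eq:goodball}
\|DG\,\one_{A\cap B(x_0,r)}\|^m\leq\frac{2^n|\B|M^m}{N|E'|}\,r^n .
\end{equation}
Define
$$g(y)=\frac1r\,DF(x_0)^{-1}\big(G(x_0+ry)-F(x_0)\big),\qquad y\in\B .$$

By \eqref{eq:Gfk}, the linear homotopy from $f_k$ to $G$ never identifies two points at distance at least $\delta r$. Thus (i) follows from Proposition \ref{prop:lk} and $J_F(x_0)<0$.

For $x=x_0+ry$, \eqref{eq:density} gives $|rDF(x_0)u(y)-(G(x)-F(x))|\leq\theta r$. Hence $|u(y)|\geq\delta$ implies $|G(x)-F(x)|\geq\theta r$, and so $|\{|u|\geq\delta\}|<\eps_1$ by \eqref{eq:density} and \eqref{eq:Gf}. If in addition $|u(y)|\leq2$, then $x\in A$. By \eqref{eq:goodball},
$$\|Dg\,\one_{\{\delta\leq|u|\leq2\}}\|^m\leq\frac{2^n|\B|\Lambda^mM^m}{N|E'|}.$$
This is less than $\eps_1$ if $N$ was chosen large enough, and (ii) follows.
\end{proof}

The second tool concerns three surfaces in $\R^4$. For a mapping $\tau$ of the torus $\mathbb T^2=(\R/2\pi\mathbb Z)^2$ into $\R^4$, let $\tau_1=\tau(\cdot,0)$ and $\tau_2=\tau(0,\cdot)$. If $\alpha,\beta$ are mappings of closed oriented surfaces whose images miss that of $\tau$, we put
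$$[\tau;\alpha,\beta]=\lk(\tau_1,\alpha)\lk(\tau_2,\beta)-\lk(\tau_2,\alpha)\lk(\tau_1,\beta).$$
The next lemma is a form of the known relation between the triple linking numbers of a surface-link, which go back to Sanderson (see \cite{CKSS}). We include a proof because our surfaces are not embedded.

\begin{lemma}[Three Surfaces Lemma]\label{lem:three}
Let $\alpha:\Ss^2\to\R^4$ and $\beta,\gamma:\mathbb T^2\to\R^4$ be smooth mappings with pairwise disjoint images. Then
$$[\beta;\alpha,\gamma]=[\gamma;\alpha,\beta].$$
\end{lemma}

\begin{proof}
Choose $s>0$ so that the closed $s$-neighborhoods of the three images are disjoint. Let $\mu$ be a smooth $4$-form with integral $1$ and compact support in $B(0,s)$. Pull $\mu$ back by $(x,t)\mapsto x-\alpha(t)$ and integrate over $t\in\Ss^2$. The result is a closed $2$-form $\eta_\alpha$ on $\R^4$, supported in the $s$-neighborhood of the image of $\alpha$. If a $2$-form $\xi$ is closed in this neighborhood, then the substitution $z=x-\alpha(t)$ and homotopy invariance give
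\begin{equation}\label{eq:dual}
\int_{\R^4}\eta_\alpha\wedge\xi=\int_{\R^4}\Big(\int_{\Ss^2}(\alpha+z)^*\xi\Big)\mu(z)=\int_{\Ss^2}\alpha^*\xi .
\end{equation}
By the Poincar\'e lemma with compact supports (\cite[\S4]{BT}), $\eta_\alpha=d\omega_\alpha$ for a compactly supported $1$-form $\omega_\alpha$. If $\lambda$ is a smooth loop outside the neighborhood, then Stokes' theorem on a singular disc spanning $\lambda$ and \eqref{eq:lkdeg} give $\int_\lambda\omega_\alpha=\lk(\lambda,\alpha)$. Define $\eta_\beta,\omega_\beta$ and $\eta_\gamma,\omega_\gamma$ in the same way.

Each of the three $1$-forms is closed in the neighborhoods of the other two surfaces. Therefore \eqref{eq:dual} yields
\begin{align*}
0&=\int_{\R^4}d(\omega_\alpha\wedge\omega_\beta\wedge\omega_\gamma)\\
&=\int_{\Ss^2}\alpha^*(\omega_\beta\wedge\omega_\gamma)-\int_{\mathbb T^2}\beta^*(\omega_\alpha\wedge\omega_\gamma)+\int_{\mathbb T^2}\gamma^*(\omega_\alpha\wedge\omega_\beta).
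\end{align*}
The first term vanishes, because closed $1$-forms on $\Ss^2$ are exact. On $\mathbb T^2$, the integral of a product of two closed $1$-forms is the determinant of their periods. So the other two integrals are $[\beta;\alpha,\gamma]$ and $[\gamma;\alpha,\beta]$.
\end{proof}

\subsection{The sign of the Jacobian - proof}

We suppose that $J_f<0$ on a set of positive measure. In each of the two proofs below we first fix a configuration of surfaces and a number $\delta<\frac1{10}$. Then we take $g,u,w$ from Lemma \ref{lem:scale} with $\eps$ sufficiently small. The constants $c$ do not depend on $\eps$. We put
$$\varphi=\min\{(|u|-\delta)_+,\delta\}.$$
On any smooth submanifold of $\B$ we have $|D\varphi|\leq w$ almost everywhere. Moreover, $w\geq1$ wherever $\varphi>0$. If $\Sigma\subset B(0,\frac12)$ is a compact $j$-dimensional submanifold and $h\geq0$ is a Borel function, then Fubini's theorem gives
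\begin{equation}\label{eq:fubini}
\int_{B(0,\delta)}\int_{\Sigma+z}h\,d\Ha^j\,dz\leq\Ha^j(\Sigma)\int_\B h .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limit} for $n\neq4$]
Take round spheres of dimensions $m$ and $n-1-m\leq m$ with linking number $1$. We may assume that they lie in round $m$-spheres $\Sigma_1,\Sigma_2\subset B(0,\frac12)$. Let $5\delta$ be less than the distance between the two linked spheres.

Apply \eqref{eq:fubini} to $h=\one_{\{w>t\}}$, use H\"older's inequality in $z$, and integrate in $t$. We get
$$\int_{B(0,\delta)}\|w\|_{L^{m,1}(\Sigma_i+z)}\,dz\leq c\|w\|\leq c\eps,\qquad i=1,2.$$
So there is $z\in B(0,\delta)$ with $\|w\|_{L^{m,1}(\Sigma_i+z)}\leq c\eps$ for both $i$. For small $\eps$, the function $\varphi$ must vanish somewhere on $\Sigma_i+z$, and then $\varphi<\delta$ on all of $\Sigma_i+z$ by \eqref{eq:stein}. Thus $|g-\id|<2\delta$ on the translated link. The linear homotopy shows that $g$ preserves its linking number. This contradicts Lemma \ref{lem:scale}(i).
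\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit} for $n=4$]
We divide the argument into four steps.

\subsection*{Step 1: A sphere and two tori}
For $\theta\in\R/2\pi\mathbb Z$ and $\xi\in\R^3$ with $|\xi|\leq3$, let
$$\Theta(\theta,\xi)=\tfrac1{20}\big((4+\xi_1)\cos\theta,\,(4+\xi_1)\sin\theta,\,\xi_2,\,\xi_3\big).$$
This is an embedding into $B(0,\frac12)$. Define
\begin{gather*}
\alpha(\xi)=\Theta(0,3\xi)\quad\text{for }\xi\in\Ss^2,\\
\beta(\theta,s)=\Theta\big(\theta,(\cos s,\sin s,0)\big),\qquad
\gamma(\theta,s)=\Theta\big(\theta,(1+\cos s,0,\sin s)\big).
\end{gather*}
The tori are obtained by rotating a Hopf link, as in \cite{CKSS}. The three images are disjoint. Let $10\delta$ be less than their mutual distances.

The circle $\beta_1$ crosses the flat $3$-ball bounded by $\alpha$ once and transversally, so $\lk(\beta_1,\alpha)=\pm1$. The flat disc bounded by $\beta_2$ misses $\alpha$ and meets $\gamma$ only at $\gamma(0,\pi)$, transversally. So $\lk(\beta_2,\alpha)=0$ and $\lk(\beta_2,\gamma)=\pm1$. Hence
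\begin{equation}\label{eq:nonzero}
[\beta;\alpha,\gamma]=\pm1 .
\end{equation}
Below we translate each surface once, by a vector shorter than $\delta$, and keep its name. This preserves \eqref{eq:nonzero}, and the mutual distances remain at least $8\delta$.

\subsection*{Step 2: Choice of $\alpha$ and $\beta$}
Let $X$ be the union of the images of $\alpha$ and $\beta$. By \eqref{eq:fubini} with $h=w^2$, we can translate $\alpha$ and $\beta$ by a common vector so that
\begin{equation}\label{eq:slice}
\int_Xw^2\,d\Ha^2+\int_{\beta_1}w^2\,d\Ha^1+\int_{\beta_2}w^2\,d\Ha^1\leq c\eps^2 .
\end{equation}
For small $\eps$, the function $\varphi$ vanishes somewhere on each circle $\beta_i$ and has oscillation at most $c\eps$ there. Therefore
\begin{equation}\label{eq:circles}
|g-\id|<2\delta\quad\text{on the circles $\beta_1$ and $\beta_2$.}
\end{equation}

\subsection*{Step 3: Choice of $\gamma$}
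Let $\chi:\R\to[0,1]$ be smooth, with $\chi(t)=1$ for $t\leq\delta$ and $\chi(t)=0$ for $t\geq2\delta$. Put $\tilde g=\id+\chi(|u|)u$. Then $|\tilde g-\id|\leq2\delta$, we have $\tilde g=g$ on $\{|u|<\delta\}$, and $|D\tilde g|\leq cw$ on $\{|u|\geq\delta\}$.

Let $X'=X\cap\{|u|\geq\delta\}$. Let $Y$ be the union of the image of $\gamma$ and the flat discs $\Delta_1,\Delta_2$ bounded by the round circles $\gamma_1,\gamma_2$. By the area formula on $X\times Y$ and \eqref{eq:slice}, the two subsets
$$\{g(x)-y:x\in X',\ |u(x)|\leq2,\ y\in Y\},\qquad\{\tilde g(x)-y:x\in X',\ y\in Y\}$$
of $\R^4$ have measure at most $c\,\Ha^2(Y)\int_Xw^2\leq c\eps^2$. For small $\eps$, some vector in $B(0,\delta)$ belongs to neither of them. We translate $\gamma$ and its discs by this vector. Since $Y\subset\B$, and since $|u(x)|>2$ implies $g(x)\notin\B$, we now have
\begin{equation}\label{eq:miss}
\big(g(X')\cup\tilde g(X')\big)\cap Y=\emptyset .
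\end{equation}

\subsection*{Step 4: Final contradiction}
The set $g(X)$ misses the image of $\gamma$. For points of $X'$ this is \eqref{eq:miss}, and the other points move by less than $\delta$. The images of $g\circ\alpha$ and $g\circ\beta$ are disjoint by Lemma \ref{lem:scale}(i). So Lemma \ref{lem:three} applies both to $(\alpha,\beta,\gamma)$ and to $(g\circ\alpha,g\circ\beta,\gamma)$.

For $i=1,2$, Lemma \ref{lem:scale}(i) gives $\lk(g\circ\beta_i,g\circ\alpha)=-\lk(\beta_i,\alpha)$, while \eqref{eq:circles} gives $\lk(g\circ\beta_i,\gamma)=\lk(\beta_i,\gamma)$. Hence
\begin{equation}\label{eq:left}
[g\circ\beta;g\circ\alpha,\gamma]=-[\beta;\alpha,\gamma].
\end{equation}

Next, consider the mappings $y-g(\alpha(t))$ and $y-\tilde g(\alpha(t))$ on $\Delta_i\times\Ss^2$. By \eqref{eq:miss}, all their zeros lie in the open set $\{|u(\alpha(t))|<\delta\}$, where the two mappings coincide. So they have the same degree. By \eqref{eq:lkdeg} and $|\tilde g-\id|\leq2\delta$,
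$$\lk(\gamma_i,g\circ\alpha)=\lk(\gamma_i,\tilde g\circ\alpha)=\lk(\gamma_i,\alpha).$$
The same argument applies to $\beta$. Hence
\begin{equation}\label{eq:right}
[\gamma;g\circ\alpha,g\circ\beta]=[\gamma;\alpha,\beta].
\end{equation}
Lemma \ref{lem:three}, \eqref{eq:left} and \eqref{eq:right} give $-[\beta;\alpha,\gamma]=[\beta;\alpha,\gamma]$, which contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Homeomorphisms with negative Jacobian}\label{sec:example}

Let $n$ and $p$ be as in Theorem \ref{thm:example}. If $n=4$, we may increase $p$ and assume that $1<p<2$. We work with skeleta of dimension
$$d=m\quad\text{if }n\geq5,\qquad d=1\quad\text{if }n=4 .$$
In both cases $p<d+1<n-1$. We write $x=(x',x_n)$ and $\pi(x)=x'$, and we put $Q_a=[-a,a]^n$.

Fix $0<a<b<1$ and let $W=(-b,b)^n$. Choose a PL function $\zeta:\R^n\to[0,1]$ with compact support in $W$ and with $\zeta=1$ in a neighborhood of $Q_a$. The mapping that we want to imitate by homeomorphisms is the fold
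\begin{equation}\label{eq:fold}
v(x)=\big(x',(1-2\zeta(x))x_n\big).
\end{equation}
It equals $R$ near $Q_a$ and the identity outside $W$. We call a homeomorphism of a cube, of its boundary, or of a simplex onto itself \emph{regular} if it is bi-Lipschitz and of class $\mathcal C^1$ outside a closed null set.

\subsection{Negative Jacobian - new tools}

For $k\geq3$, let $\lambda_k:[0,1]\to[0,1]$ be affine on $[0,\frac1k]$ and on $[\frac1k,1]$, with $\lambda_k(0)=0$, $\lambda_k(\frac1k)=1-\frac1k$ and $\lambda_k(1)=1$. The first lemma passes from the boundary of a cube to the cube.

\begin{lemma}[Squeezing Lemma]\label{lem:squeeze}
Let $F\subset\R^n$ be a closed cube of dimension $j>p$ centered at $0$. Let $\phi$ be a regular homeomorphism of its relative boundary $\partial F$, and let $G$ be piecewise analytic near $F$. For $z\in\partial F$ and $0<t\leq1$ put
$$\phi_k(tz)=\lambda_k(t)\phi(z),\qquad \phi_k(0)=0,\qquad G_*(tz)=G(\phi(z)).$$
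Then $\phi_k$ are regular homeomorphisms of $F$ extending $\phi$, and $G\circ\phi_k\to G_*$ in $W^{1,p}(F)$. Moreover,
$$\frac1{\Ha^j(F)}\int_F|DG_*|^p\leq\frac{c(j,p)}{\Ha^{j-1}(\partial F)}\int_{\partial F}|D(G\circ\phi)|^p .$$
\end{lemma}

\begin{proof}
The mapping $\phi_k$ is the composition of the regular homeomorphisms $tz\mapsto\lambda_k(t)z$ and $tz\mapsto t\phi(z)$. Put $\phi_*(tz)=\phi(z)$, so that $\phi_k=\lambda_k(t)\phi_*$. For $t>0$ we have $\lambda_k(t)\to1$, $\lambda_k'(t)\to0$ and $\lambda_k'(t)\leq1/t$. Hence $\phi_k\to\phi_*$ and $D\phi_k\to D\phi_*$ almost everywhere, and $|D\phi_k(tz)|\leq c/t$ with $c$ independent of $k$. The function $tz\mapsto t^{-p}$ is integrable on $F$, since $p<j$, and $G$ is Lipschitz on $F$. The convergence now follows from Lemma \ref{lem:chain} and dominated convergence. To get the estimate, integrate $|DG_*(tz)|\leq c(j)\,t^{-1}|D(G\circ\phi)(z)|$.
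\end{proof}

The next lemma is the standard way to make a Cantor set thin.

\begin{lemma}\label{lem:cantor}
Let $C_0\subset\R$ be a compact set containing no dyadic rational, and let $C=C_0^n$. Let $O\supset C$ be an open set each of whose components meets $\{x_n=0\}$. Then there is a homeomorphism $S_0$ of $\R^n$, equal to the identity outside a compact subset of $O$ and PL on $\R^n\setminus C$, such that $S_0(C)$ lies in a finite union of lines contained in $\{x_n=0\}$.
\end{lemma}

\begin{proof}
The set $C$ misses the boundaries of all dyadic cubes. By slightly shrinking small dyadic cubes, we find finite families $\mathcal G_1,\mathcal G_2,\dots$ of disjoint closed cubes meeting $C$, with diameters tending to $0$, such that the interiors of the cubes of each family cover $C$. We can arrange that the cubes of $\mathcal G_1$ lie in $O$ and that each cube of $\mathcal G_{k+1}$ lies in the interior of a cube of $\mathcal G_k$.

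Finitely many disjoint cubes in a connected open set can be carried onto arbitrarily small cubes with prescribed distinct centers in that set. This can be done by a PL homeomorphism which is compactly supported in the set and has the form $x\mapsto sx+x_0$, $s>0$, on each cube. Indeed, we shrink the cubes and then slide them one at a time along polygonal paths.

Apply this first to $\mathcal G_1$ in the components of $O$, with new centers in $\{x_n=0\}$. Inductively, apply it inside the current image of each cube of $\mathcal G_k$ to the images of the cubes of $\mathcal G_{k+1}$. Place their centers on the line parallel to the $x_1$-axis through the center of the larger cube, and make their diameters less than $1/k$. The resulting compositions and their inverses converge uniformly, and near each point outside $C$ the sequence is eventually constant. The limit is $S_0$.
\end{proof}

We now turn to the main tool. Let $Z\subset\{x_n=0\}$ be compact, possibly empty. Let $K\subset Q\setminus Z$ be a simplicial complex of dimension at most $d$ such that each compact subset of $\R^n\setminus Z$ meets only finitely many simplices. We identify $K$ with the union of its simplices, so $K\cup Z$ is compact. The relative interior of a simplex $\sigma$ is denoted by $\sigma^\circ$.

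\begin{definition}\label{def:gp}
We say that $K$ is in \emph{general position} if the following holds.
\begin{itemize}
\item[(G1)] The projections of any $n$ or fewer vertices are affinely independent.
\item[(G2)] $\pi(K)\cap\pi(Z)=\emptyset$.
\item[(G3)] Let $j\in\{2,3\}$, and let $\sigma_1,\dots,\sigma_j$ be simplices each of which has a vertex not belonging to the preceding ones. Then the convex set
$$\{(x^1,\dots,x^j)\in\sigma_1^\circ\times\dots\times\sigma_j^\circ:\pi(x^1)=\dots=\pi(x^j)\}$$
is empty or has dimension $\sum_i\dim\sigma_i-(j-1)(n-1)$.
\end{itemize}
\end{definition}

\begin{lemma}[Crossing Lemma]\label{lem:cross}
Let $K$ be in general position, and let a number $\eps_\sigma>0$ be given for every $d$-simplex $\sigma$. Then there are homeomorphisms $\psi$ of $\R^n$ and $\rho$ of $K$ with the following properties.
\begin{itemize}
\item[(i)] We have $\pi\circ\psi=\pi$, and $\psi=\id$ on $Z$ and outside $W$. On $\R^n\setminus Z$ the mapping $\psi$ is piecewise analytic and locally bi-Lipschitz.
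\item[(ii)] The mapping $\rho$ is the identity on simplices of dimension less than $d$, and it is a regular homeomorphism of each $d$-simplex.
\item[(iii)] Every $d$-simplex $\sigma$ contains a Borel set $E_\sigma$ such that
$$\psi\circ\rho=v\ \text{ on }\sigma\setminus E_\sigma,\qquad\int_{E_\sigma}\big(1+|D(\psi\circ\rho)|^p\big)<\eps_\sigma .$$
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{crossing} is a pair $(x,y)\in K\times K$ with $\pi(x)=\pi(y)$ and $x_n<y_n$. We call $x$ a \emph{lower point} and $y$ an \emph{upper point}. In Steps 1--3 we modify the last component $v_n$ of $v$ to a function $w$ on $K$ with
\begin{equation}\label{eq:order}
w(x)<w(y)\quad\text{for every crossing }(x,y).
\end{equation}
In Step 4 we extend $(\pi,w)$ to the homeomorphism $\psi$.

Put $V=\R^{n-1}\setminus\pi(Z)$. By (G2) we have $\pi(K)\subset V$. Each compact subset of $V$ meets the projections of only finitely many simplices.

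\subsection*{Step 1: The set of crossings}
Let $(x,y)\in\sigma^\circ\times\tau^\circ$ be a crossing. By (G1), the simplices $\sigma$ and $\tau$ together have at least $n+1$ vertices. For $n=4$, $d=1$ this is impossible. In that case we put $w=v_n$, $\rho=\id$, $E_\sigma=\emptyset$ and go to Step 4.

Now let $n\geq5$, so that $d=p=m\geq2$. Then $\sigma$ and $\tau$ each have at least $n-m\geq3$ vertices, and they share at most $2m+1-n\leq1$ of them. In particular, $x$ and $y$ are not vertices. We record four consequences.

(A) \emph{A vertical line contains at most two points of $K$.} Otherwise (G3) would apply with $j=3$, whereas $3m-2(n-1)<0$.

(B) \emph{If $x\in K$ is not a vertex, then $\pi$ is injective on the union of the simplices containing $x$.} Indeed, two such simplices share at least two vertices, so together they have at most $2m\leq n$, and (G1) applies.

(C) \emph{The crossings in $\sigma^\circ\times\tau^\circ$ form the empty set, a point, or an open segment. A segment occurs only if $n=2m$, so that $m\geq3$, and $\dim\sigma=\dim\tau=m$.} This is (G3) with $j=2$. Note that $y_n-x_n$ has constant sign on the convex set in (G3), because $\sigma^\circ\cap\tau^\circ=\emptyset$.

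(D) \emph{Each lower point has a neighborhood containing no upper point, and vice versa.} By compactness of $K\cup Z$, (G2) and (B), a point of $K$ that is a limit of upper points is an upper point or a vertex. A lower point is neither, by (A). The other case is symmetric.

\subsection*{Step 2: Isolated crossings}
Let $P\subset K$ consist of all vertices, and of both points of every pair that is a single point or an endpoint of a segment in (C). Each simplex contains finitely many points of $P$. Choose disjoint balls $B(q,s_q)$, $q\in P$, with $s_q<1$, each meeting only those simplices that contain its center. On $K$ define
$$\chi(x)=\sum_{q\in P}\min\Big\{1,\frac{(\log(s_q/|x-q|))_+}{\log(1/s_q)}\Big\},\qquad w_1=(1-\chi)v_n+\chi x_n .$$
Then $|w_1|\leq|x_n|$, and $w_1=x_n$ near $P$ and outside $\spt\zeta$. For an $m$-simplex $\sigma$,
$$\int_{\sigma\cap B(q,s_q)}|D\chi|^m\leq c\,(\log(1/s_q))^{1-m}.$$
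Since $m\geq2$, we can choose the radii so small that, for every $m$-simplex $\sigma$, the set $E^1_\sigma=\sigma\cap\bigcup_qB(q,s_q)$ satisfies
\begin{equation}\label{eq:E1}
\int_{E^1_\sigma}\big(1+|D(\pi,w_1)|^m\big)<\tfrac12\eps_\sigma .
\end{equation}
From now on $w_1$ is fixed. It is Lipschitz on each simplex.

Call a crossing $(x,y)$ \emph{wrong} if $w_1(x)\geq w_1(y)$. Both points of a wrong crossing lie in $W$. Indeed, at least one of them lies in $\spt\zeta\subset W$, and there $|w_1|<b$. If the other one were outside $W$, it would keep its height, which is at least $b$ in absolute value, and the order would be preserved.

Wrong crossings occur only on the segments from (C), and they stay away from the endpoints. So, in each segment that has wrong crossings, we can choose a non-degenerate compact subsegment $e\subset W\times W$ containing all of them.

\subsection*{Step 3: Segments of crossings}
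The lower and the upper points of $e$ form compact segments $I_e^-$ and $I_e^+$ in the interiors of $m$-simplices. Both are affine bijective images of $e$, because $\pi$ is injective on each simplex. By (A), all the segments $I_e^\pm$ are pairwise disjoint. Each simplex contains finitely many of them. Let $M_e>0$ be the maximum of $|x_n|$ on $I_e^-\cup I_e^+$, and choose $a_e$ with
$$M_e<a_e<\min\{b,2M_e\}.$$
Choose pairwise disjoint neighborhoods $U_e^\pm$ of $I_e^\pm$ in $K$, compactly contained in $W$ and in the corresponding open simplices, on which $|x_n|<a_e$. By (D) we may assume that $U_e^-$ contains no upper point and $U_e^+$ no lower point.

Divide $e$ into $N=N_e$ equal parts, numbered in order. For each odd part, take the $m$-dimensional disc in $K$ whose diameter is the corresponding part of $I_e^-$. For each even part, do the same on $I_e^+$. The radii of these discs are at most $c/N$. The concentric open discs of twice the radius, which we call \emph{doubled discs}, are pairwise disjoint. For large $N$ they lie in $U_e^\pm$.

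Consider one disc, with center $q$ and radius $r<1$. On its doubled disc put
$$\vartheta(x)=\min\Big\{1,2-\frac{|x-q|}r\Big\},\qquad w=(1-\vartheta)w_1\pm\vartheta a_e,$$
with the sign $-$ in $U_e^-$ and the sign $+$ in $U_e^+$. Outside all doubled discs put $w=w_1$.

Then $w\leq w_1$ at all lower points and $w\geq w_1$ at all upper points. So \eqref{eq:order} holds for crossings that were not wrong. If $(x,y)$ lies in an odd part of $e$, then $w(x)=-a_e<w_1(y)\leq w(y)$. If it lies in an even part, then $w(x)\leq w_1(x)<a_e=w(y)$. This proves \eqref{eq:order}.

It remains to make the energy small by a reparametrization. Let $t_0=2r\exp(-1/r)$. On the doubled disc put $\rho(q+t\xi)=q+\mu(t)\xi$ for $|\xi|=1$, where
$$\mu(t)=\begin{cases}rt/t_0,&0\leq t\leq t_0,\\ 2r+r^2\log\dfrac t{2r},&t_0\leq t\leq2r.\end{cases}$$
Outside all doubled discs put $\rho=\id$. Since $\mu(t_0)=r$ and $\mu(2r)=2r$, property (ii) holds. For $t<t_0$ we have $|D\rho|=r/t_0$ and $\vartheta\circ\rho=1$. For $t_0<t<2r$ we have $|D\rho|\leq2r/t$ and $\vartheta\circ\rho=r\log(2r/t)$, so $|D(\vartheta\circ\rho)|=r/t$. Furthermore,
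$$|D((\pi,w)\circ\rho)|\leq c\big(|D\rho|+|D(\vartheta\circ\rho)|\big),$$
where $c$ depends on the Lipschitz constant of $w_1$ on the simplex but not on $N$. Hence the integral of $1+|D((\pi,w)\circ\rho)|^m$ over the doubled disc is at most
$$cr^m+c\int_{t_0}^{2r}\Big(\frac rt\Big)^mt^{m-1}\,dt\leq c\,r^{m-1}.$$
The sum over the $N$ discs belonging to $e$ is at most $cN^{2-m}$. This tends to $0$, because $m\geq3$ by (C). We choose the numbers $N_e$ so large that the doubled discs in each $\sigma$ contribute less than $\frac12\eps_\sigma$. Let $E_\sigma$ be the union of $E_\sigma^1$ and these discs. By \eqref{eq:E1}, property (iii) holds with $(\pi,w)$ in place of $\psi$.

\subsection*{Step 4: Extension to $\R^n$}
Besides \eqref{eq:order}, the function $w$ has the following properties, for $n=4$ as well as for $n\geq5$. It is locally the restriction of a piecewise analytic function. We have $|w|<b$ on $K\cap W$, and $w=x_n$ near every point of $K\setminus W$. Finally,
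\begin{equation}\label{eq:decay}
\max\{|x_n|,|w(x)|\}\to0\quad\text{as }\dist(\pi(x),\pi(Z))\to0,\ x\in K.
\end{equation}
To see \eqref{eq:decay}, let $s>0$. Only finitely many simplices meet $\{|x_n|\geq s\}$, and so only finitely many $e$ have $M_e\geq s$. Thus the maximum is less than $2s$ outside finitely many simplices, whose projections have positive distance from $\pi(Z)$.

Near each $x^0\in K$ we can write
\begin{equation}\label{eq:omega}
w(x)=x_n+\omega(\pi(x))\quad\text{for }x\in K,
\end{equation}
where $\omega$ is piecewise analytic near $\pi(x^0)$. Indeed, suppose that $\pi$ is injective on the union of the simplices containing $x^0$. Its inverse there extends to a PL mapping on $\R^{n-1}$, which we compose with a local extension of $w-x_n$. In the remaining case $n\geq5$ and $x^0$ is a vertex by (B), so we can take $\omega=0$.

For $z\in V$ let $\delta(z)=\min\{1,\dist(z,\pi(Z))\}$, with $\delta(z)=1$ if $Z=\emptyset$. We construct a neighborhood $O_z\subset B(z,\frac12\delta(z))$ of $z$, a number $b_z\in[0,b)$ and a piecewise analytic function $\Psi_z$ on $O_z\times\R$ such that
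\begin{itemize}
\item $\Psi_z=w$ on $K\cap(O_z\times\R)$,
\item $\Psi_z(x',t)=t$ for $|t|\geq b_z$,
\item $\Psi_z(x',\cdot)$ is increasing, with slope bounded below by a positive constant.
\end{itemize}
We use that, by compactness, the points of $K$ over a small neighborhood of $z$ are close to the points of $K$ over $z$.

If $z\notin\pi(W)$, we take $\Psi_z(x',t)=t$ and $b_z=0$. If $z\in\pi(W)$, let $(z,t_i)$ be the points of $K\cap W$ over $z$. There are at most two. Let $\omega_i$ be the corresponding functions from \eqref{eq:omega}. Let $M_z$ be the largest of the numbers $|t_i|$ and $|w(z,t_i)|$, or $0$ if there are no such points. Choose $b_z$ with $M_z<b_z<\min\{b,M_z+\delta(z)\}$. For small $\eta>0$ put
$$\Psi_z(x',t)=t+\omega_i(x')\ \text{ if }|t-t_i|\leq\eta,\qquad\Psi_z(x',t)=t\ \text{ if }|t|\geq b_z,$$
and interpolate affinely in $t$ on the remaining intervals. By \eqref{eq:order}, the values $w(z,t_i)\in(-b_z,b_z)$ are ordered in the same way as the $t_i$. So the three properties hold if $\eta$, and then $O_z\subset\pi(W)$, are small enough.

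Take a locally finite PL partition of unity $\{\nu_j\}$ on $V$ with $\spt\nu_j\subset O_{z_j}$. Define
$$\psi(x',t)=\Big(x',\sum_j\nu_j(x')\Psi_{z_j}(x',t)\Big)\ \text{ for }x'\in V,\qquad\psi=\id\ \text{ on }\pi(Z)\times\R .$$
Then $\psi=(\pi,w)$ on $K$, $\psi=\id$ outside $W$, and $\psi$ maps each vertical line increasingly onto itself. On $V\times\R$ it is piecewise analytic and locally bi-Lipschitz.

For $x'\in V$ let $b(x')$ be the largest $b_{z_j}$ with $\nu_j(x')\neq0$. Over $x'$, the mapping $\psi$ fixes all points with $|t|\geq b(x')$, and hence moves the others by at most $2b(x')$. If $\nu_j(x')\neq0$, then $\delta(z_j)\leq2\delta(x')$. So \eqref{eq:decay} shows that $b(x')\to0$ as $x'$ approaches $\pi(Z)$. Consequently $\psi$ is continuous on $\R^n$, and it is the identity near each point of $(\pi(Z)\times\R)\setminus Z$. A continuous bijection of $\R^n$ that is the identity outside $W$ is a homeomorphism. This proves (i) and (iii).
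\end{proof}

\subsection{Negative Jacobian - proof}

We first construct a homeomorphism that equals $R$ on a prescribed Cantor set. The last component of the fold \eqref{eq:fold} is steep when $a$ is close to $1$, so we give it a small weight. Put
$$\kappa=\frac1{\Lip(v)}\leq1,\qquad L=\diag(1,\dots,1,\kappa).$$
Then $\Lip(Lv)\leq2$.

\begin{proposition}\label{prop:block}
Let $C_0\subset(-a,a)$ be a compact set, possibly empty, containing no dyadic rational. Let $C=C_0^n$ and $\ell\in\{1,\frac12,\frac14,\dots\}$. Then there is a homeomorphism $h\in W^{1,p}(Q,\R^n)$ of $Q$ onto itself with $h=\id$ on $\partial Q$ and $h=R$ on $C$. On $Q\setminus C$ it is locally bi-Lipschitz and of class $\mathcal C^1$ outside a relatively closed null set. Moreover,
\begin{equation}\label{eq:block}
\int_{Q\setminus C}\big(|L\,Dh|^p+\ell^{-p}|L(h-v)|^p\big)\leq c(n,p)\,|Q\setminus C| .
\end{equation}
\end{proposition}

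\begin{proof}
We obtain $h$ in the form $g\circ\phi$. The mapping $g$ comes from Lemma \ref{lem:cross}, and $\phi$ is built with Lemma \ref{lem:squeeze}.

\subsection*{Step 1: The skeleton}
Let $\mathcal W$ be the family of maximal closed dyadic cubes of side at most $\ell$ contained in $Q\setminus C$. These cubes cover $Q\setminus C$, have disjoint interiors, and form a locally finite family in $Q\setminus C$. For $x\in Q\setminus C$, let $s(x)$ be the least side of a cube of $\mathcal W$ containing $x$. Let $F(x)$ be the relatively open face, of any dimension, of the dyadic grid of mesh $s(x)$ that contains $x$.

Clearly $s(y)\leq s(x)$ for $y\in\overline{F(x)}$. For $y\in F(x)$ equality holds. Otherwise a smaller cube of $\mathcal W$ containing $y$ lies in a dyadic cube $J\subset Q$ of side $s(x)$. This cube $J$ contains $F(x)$, and it meets $C$ by maximality. Then $J\setminus C$, which contains $x$, is covered by cubes of $\mathcal W$ smaller than $J$, a contradiction.

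So the sets $F(x)$ form a partition of $Q\setminus C$. We call their closures \emph{cells}. The $n$-dimensional cells are the cubes of $\mathcal W$, and the relative boundary of a $j$-cell is a finite union of $(j-1)$-cells. Let $K_0$ be the union of the cells of dimension at most $d$. Each point of $K_0$ has at least $n-d\geq2$ dyadic rational coordinates. Hence $\pi(K_0)\cap\pi(C)=\emptyset$.

The set $K_1=K_0\setminus(-a,a)^n$ is compact. We apply Lemma \ref{lem:cantor} with
$$O=\big((-a,a)^{n-1}\setminus\pi(K_1)\big)\times(-a,a)$$
and obtain $S_0$. Put $Z=S_0(C)$.

\subsection*{Step 2: General position}
Choose a locally finite triangulation of $Q\setminus C$ such that every cell is a union of simplices, $S_0$ is affine on every simplex, and the simplices meeting $\partial Q$ miss $\overline W$. Its image under $S_0$ triangulates $Q\setminus Z$. Let $\theta_i$ be the piecewise affine hat functions of those vertices of the image that do not lie in $\partial Q$, extended by zero to $\R^n$. Each $\theta_i$ is Lipschitz. Given a small $\eta\in(0,\frac12)$, put
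$$H=\id+\sum_i\theta_i\,\xi_i,\qquad\text{where }\xi_i\in\R^n,\quad|\xi_i|<\frac{2^{-i}\eta}{1+\Lip(\theta_i)},\quad i\geq 1.$$
Both the supremum and the Lipschitz constant of $H-\id$ are at most $\eta$. So $H$ is a bi-Lipschitz homeomorphism of $\R^n$. It is affine on the simplices, and it is the identity on $Z$ and outside $(-1,1)^n$. Put
$$S=H\circ S_0,\qquad T=R\circ S^{-1}\circ R .$$
The mapping $S$ is PL outside $C$, and $T$ is PL outside $R(Z)=Z$. Let $K$ be the complex of those simplices of $S(K_0)$ that do not meet $\partial Q$. For small $\eta$ the omitted simplices still miss $W$.

Choose the $\xi_i$ independently and uniformly in their balls. We claim that $K$ is almost surely in general position. There are countably many conditions, each involving finitely many vertices, so it suffices to consider one at a time. This is clear for (G1). For (G3), consider $(\pi(x^i)-\pi(x^1))_{i=2}^j$ as a function of the vertices and of the barycentric coordinates of the points $x^i$. Its derivative with respect to the projections of the new vertices of $\sigma_2,\dots,\sigma_j$ is block triangular and invertible. By the parametric form of Sard's theorem, $0$ is a regular value for almost every position of the vertices, and this gives (G3). For (G2), apply the same argument to $\pi(x)-\pi(z)$, where $x\in\sigma^\circ$ and $z$ runs over one of the finitely many lines covering $Z$. Since $d+1<n-1$, there are almost surely no zeros. We fix a choice for which $K$ is in general position.

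Next we compare $\tilde v=T\circ v\circ S$ with $v$ on $K_0$. Let $\eta$ be small. For $x\in Q_a$ we have $\zeta(S(x))=1$, and so $\tilde v(x)=R(x)=v(x)$. For $x\in K_1$ we have $S_0(x)=x$. The projection of the point $H^{-1}(R(v(H(x))))$ is within $2\eta$ of $\pi(K_1)$, so this point is also fixed by $S_0$. Hence $\tilde v=(R\circ H^{-1}\circ R)\circ v\circ H$ on $K_1$. The mapping $R\circ H^{-1}\circ R-\id$ has supremum and Lipschitz constant at most $2\eta$. So, if $\eta$ was chosen small enough in terms of $\Lip(v)$ and $\ell$, then
\begin{equation}\label{eq:vtilde}
|D(L\tilde v)|\leq3\quad\text{and}\quad|\tilde v-v|\leq\ell\quad\text{almost everywhere on each $d$-cell.}
\end{equation}

\subsection*{Step 3: Application of Lemma \ref{lem:cross}}
Take $\psi$ and $\rho$ from Lemma \ref{lem:cross}, with numbers $\eps_\sigma$ to be specified. Extend $\rho$ by the identity to the omitted simplices, on which $\psi=v=\id$. Define
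$$g=T\circ\psi\circ S\ \text{ on }\R^n,\qquad\phi=S^{-1}\circ\rho\circ S\ \text{ on }K_0,\qquad\phi=\id\ \text{ on }\partial Q .$$
The homeomorphism $g$ is the identity outside $(-1,1)^n$. Outside $C$ it is piecewise analytic and locally bi-Lipschitz. Since $\psi$ and $R$ fix $Z$ pointwise, $g=R$ on $C$. The mapping $\phi$ is a regular homeomorphism of each cell on which it has been defined. For such a cell $F$ of dimension $j\geq d$, put
$$\mathcal A(F)=\frac1{\Ha^j(F)}\int_F\big(|D(Lg\circ\phi)|^p+\ell^{-p}|L(g\circ\phi-v)|^p\big).$$
If $F\subset\partial Q$, then $\mathcal A(F)\leq1$.

On $K_0$ we have $g\circ\phi=T\circ(\psi\circ\rho)\circ S$. On a $d$-cell, this equals $\tilde v$ outside finitely many sets $S^{-1}(E_\sigma)$. The mapping $\psi\circ\rho$ sends $\sigma$ into $\pi(\sigma)\times[-1,1]$. By (G2) this compact set misses $Z$, so $T$ is Lipschitz on it. Also, $S^{-1}$ is affine on $\sigma$, and $|g\circ\phi-v|\leq\diam Q$. Hence $S^{-1}(E_\sigma)$ contributes at most $c_\sigma\eps_\sigma$ to the integral, where $c_\sigma$ does not depend on $\psi$ or $\rho$. By \eqref{eq:vtilde}, we can choose the numbers $\eps_\sigma$ so that
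$$\mathcal A(F)\leq3^p+2\quad\text{for every $d$-cell }F.$$

\subsection*{Step 4: Application of Lemma \ref{lem:squeeze}}
We extend $\phi$ to the remaining cells by induction on their dimension $j=d+1,\dots,n$. Note that $j>p$. Let $F\not\subset\partial Q$ be a $j$-cell. Then $\phi$ is already a regular homeomorphism of $\partial F$. We apply Lemma \ref{lem:squeeze}, with the origin at the center of $F$ and with $G=Lg$. Since $\Lip(Lv)\leq2$ and $F$ has side at most $\ell$,
$$|G_*(tz)-Lv(tz)|\leq|L(g\circ\phi-v)(z)|+c(n)\ell .$$
So, taking $\phi=\phi_k$ on $F$ with $k=k(F)$ large, we get
$$\mathcal A(F)\leq c(n,p)\big(1+\max\{\mathcal A(F'):F'\subset\partial F\text{ is a $(j-1)$-cell}\}\big).$$
After $n-d$ steps, $\mathcal A(F)\leq c(n,p)$ for all $F\in\mathcal W$.

Put $\phi=\id$ on $C$. The mapping $\phi$ sends each cube of $\mathcal W$ onto itself, and the diameters of these cubes tend to $0$ as they approach $C$. So $\phi$ is a homeomorphism of $Q$. Let $h=g\circ\phi$. It has the stated values on $\partial Q$ and on $C$, and the stated regularity on $Q\setminus C$. Summing over $\mathcal W$ gives \eqref{eq:block}.

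It remains to check that $h\in W^{1,p}$ across $C$. Let $u$ be a component of $h-R$. It is continuous and vanishes on $C$. On $Q\setminus C$ it is locally Lipschitz with gradient in $L^p$. For $s>0$, the function $(|u|-s)_+\operatorname{sgn}u$ vanishes near $C$, so it is Lipschitz on $Q$. As $s\to0$, these functions converge uniformly to $u$, and their gradients converge in $L^p$ by dominated convergence. Hence $u\in W^{1,p}(Q)$.
\end{proof}

To reach $J_f<0$ almost everywhere we iterate the construction, as was done in \cite{CDH} for $p<\frac32$. We first remove the weight $L$ by composing with a mapping that strongly compresses one direction.

\begin{proof}[Proof of Theorem \ref{thm:example}]
For the Moreover part, apply Proposition \ref{prop:block} with $C=\emptyset$ and $\ell=2^{-k}$. The resulting homeomorphisms $f_k$ are bi-Lipschitz and equal to the identity on $\partial Q$, so $J_{f_k}>0$ almost everywhere. By \eqref{eq:block} they are bounded in $W^{1,p}$ and converge to $v$ in $L^p$. Since $p>1$, they converge weakly in $W^{1,p}$, and $v=R$ on $Q_a$.

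We turn to the main part. Let $X$ be $Q$ or $\overline\B$. Call a homeomorphism $f\in W^{1,p}$ of $X$ onto itself \emph{admissible} if $f=\id$ on $\partial X$ and there are a compact set $C_f$ and an open set $U_f$, disjoint and together of full measure in $X$, such that
\begin{itemize}
\item $J_f<0$ almost everywhere on $C_f$,
\item $f$ is of class $\mathcal C^1$ with $J_f>0$ on $U_f$.
\end{itemize}
We put
$$\mathcal E(f)=\int_{U_f}\big(1+|Df|^p\big).$$
The mapping $h$ from Proposition \ref{prop:block} is admissible with $C_h=C$, because $Dh=R$ almost everywhere on $C$.

Suppose that $f$ is admissible. Take finitely many disjoint closed cubes or balls in $U_f$. On each of them, precompose $f$ with an admissible mapping conjugated by a similarity. The result is again admissible, and its compact set contains $C_f$. We use this operation twice.

\subsection*{Step 1: A mapping with small $\mathcal E$}
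We construct an admissible homeomorphism $\Gamma$ of $\overline\B$ with
\begin{equation}\label{eq:Gamma}
\mathcal E(\Gamma)\leq\tfrac18|\B| .
\end{equation}
In this step $c$ depends only on $n$ and $p$. Given $\eps>0$, choose $a$ and $C_0$ so that $|Q\setminus C|<\eps$. Proposition \ref{prop:block} with $\ell=1$ gives $h$ with
\begin{equation}\label{eq:hsmall}
\int_{Q\setminus C}\big(1+|L\,Dh|^p\big)\leq c\eps .
\end{equation}

Choose $k\geq3$ with $\frac1{k-1}\leq\kappa$ and $k^{p-n}\leq\eps$. Let $\Phi(x)=\lambda_k(|x|)\frac x{|x|}$ on $\overline\B$. This mapping is admissible, with $C_\Phi=\emptyset$. In the annulus $A=\{\frac1k<|x|<1\}$ its radial derivative is $\frac1{k-1}\leq\kappa$, and its tangential derivatives are at most $1/|x|$.

Let $x_0\in A$, and let $\Xi$ be a rotation taking the $n$-th coordinate vector to $x_0/|x_0|$. Then $|D\Phi(x_0)\Xi L^{-1}|\leq1/|x_0|$. By continuity, every sufficiently small cube $J=x_0+r\Xi Q\subset A$ satisfies
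\begin{equation}\label{eq:J}
\max_{y\in J}|D\Phi(y)\Xi L^{-1}|\leq2\min_{x\in J}|x|^{-1}.
\end{equation}
By Vitali's covering theorem, there are finitely many disjoint cubes $J_i$ of this kind with $\int_{A\setminus\bigcup J_i}|x|^{-p}<\eps$. On each of them put
$$\Gamma(x_0+r\Xi y)=\Phi(x_0+r\Xi h(y)),\qquad y\in Q,$$
and let $\Gamma=\Phi$ elsewhere. By \eqref{eq:J} and \eqref{eq:hsmall}, the cube $J_i$ contributes at most $c\eps\int_{J_i}|x|^{-p}$ to $\mathcal E(\Gamma)$. The rest of $A$ contributes at most $2\eps$, and $B(0,\frac1k)$ at most $ck^{p-n}$. Since $p<n$, we get $\mathcal E(\Gamma)\leq c\eps$. For small $\eps$ this is \eqref{eq:Gamma}. We fix such a $\Gamma$.

\subsection*{Step 2: Iteration}
Let $g_0=\id$ on $Q$, and suppose that an admissible $g_k$ is given. By Vitali's theorem, we can choose finitely many disjoint closed balls $B_i\subset U_{g_k}$ such that
\begin{itemize}
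\item $B_i$ and $g_k(B_i)$ have diameters less than $2^{-k}$,
\item $M_i:=\max_{B_i}(1+|Dg_k|^p)\leq2\min_{B_i}(1+|Dg_k|^p)$,
\item the set $U_{g_k}\setminus\bigcup_iB_i$ contributes at most $\frac14\mathcal E(g_k)$ to $\mathcal E(g_k)$.
\end{itemize}
Let $\Gamma_i$ be the rescaled copy of $\Gamma$ on $B_i$. Put $g_{k+1}=g_k\circ\Gamma_i$ on $B_i$, and $g_{k+1}=g_k$ elsewhere. On $B_i$ we have $1+|Dg_{k+1}|^p\leq M_i(1+|D\Gamma_i|^p)$. Moreover, $\sum_iM_i|B_i|\leq2\mathcal E(g_k)$. By \eqref{eq:Gamma},
$$\mathcal E(g_{k+1})\leq\tfrac14\mathcal E(g_k)+\tfrac18\sum_iM_i|B_i|\leq\tfrac12\mathcal E(g_k).$$
In the same way,
$$\int_Q|Dg_{k+1}-Dg_k|^p\leq c(\Gamma)\,\mathcal E(g_k).$$

The mappings $g_{k+1}$ and $g_k$ differ by at most $2^{-k}$, and so do their inverses. Therefore $g_k$ converges uniformly and in $W^{1,p}$ to a homeomorphism $f$ of $Q$ with $f=\id$ on $\partial Q$. The sets $C_{g_k}$ increase, and $f=g_k$ on $C_{g_k}$. Hence $J_f=J_{g_k}<0$ almost everywhere on $C_{g_k}$. Since $|Q\setminus C_{g_k}|\leq\mathcal E(g_k)\to0$, we have $J_f<0$ almost everywhere in $Q$.
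\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} R.~Bott and L.~W. Tu. \emph{Differential Forms in Algebraic Topology}. Springer, 1982.

\bibitem{BHM} O.~Bouchala, S.~Hencl, and A.~Molchanova. Injectivity almost everywhere for weak limits of Sobolev homeomorphisms. arXiv:1912.05413.

\bibitem{BCFK} J.~Brazas, G.~R. Conner, P.~Fabel, and C.~Kent. On $\R$-trees, homotopies, and covering maps. Preprint, 2024.

\bibitem{CDH} D.~Campbell, L.~D'Onofrio, and S.~Hencl. A sense preserving Sobolev homeomorphism with negative Jacobian almost everywhere. arXiv:2003.03214.

\bibitem{CHT} D.~Campbell, S.~Hencl, and V.~Tengvall. Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian. \emph{Adv. Math.}, 331:748--829, 2018.

\bibitem{CKSS} J.~S. Carter, S.~Kamada, M.~Saito, and S.~Satoh. A theorem of Sanderson on link bordisms in dimension 4. \emph{Algebr. Geom. Topol.}, 1:299--310, 2001.

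\bibitem{EG} L.~C. Evans and R.~F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, revised edition, 2015.

\bibitem{GH} P.~Goldstein and P.~Haj\l{}asz. Jacobians of $W^{1,p}$ homeomorphisms, case $p=[n/2]$. arXiv:1812.11888.

\bibitem{Hencl} S.~Hencl. Ball--Evans approximation problem: recent progress and open problems. arXiv:2502.01336.

\bibitem{HM} S.~Hencl and J.~Mal\'y. Jacobians of Sobolev homeomorphisms. \emph{Calc. Var. Partial Differential Equations}, 38:233--242, 2010.

\bibitem{HO} S.~Hencl and J.~Onninen. Jacobian of weak limits of Sobolev homeomorphisms. \emph{Adv. Calc. Var.}, 11:65--73, 2018.

\bibitem{HV} S.~Hencl and B.~Vejnar. Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$. \emph{Arch. Ration. Mech. Anal.}, 219:183--202, 2016.

\bibitem{Petr} J.~Petr. Jacobians of BV homeomorphisms and their weak-* limits. arXiv:2609.11502.

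\bibitem{RS} C.~P. Rourke and B.~J. Sanderson. \emph{Introduction to Piecewise-Linear Topology}. Springer, 1972.

\bibitem{Stein} E.~M. Stein. Editor's note: the differentiability of functions in $\R^n$. \emph{Ann. of Math.}, 113:383--385, 1981.

\bibitem{White} B.~White. Infima of energy functionals in homotopy classes of mappings. \emph{J. Differential Geom.}, 23:127--142, 1986.

\end{thebibliography}

\end{document}
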